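# A negative solution of the smooth realization problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an ergodic transformation of entropy zero that is not isomorphic to any volume-preserving $C^\infty$ diffeomorphism of any compact manifold. In fact, no transformation Kakutani equivalent to it is a factor of any $C^{1+\alpha}$ map of a compact manifold with an absolutely continuous invariant measure. There are also mixing examples, and K-automorphism examples of every finite positive entropy. A generic measure-preserving transformation is not such a factor either. The obstruction is a new summability law for the dependence between the past and the future of a smooth system.

## 1. Introduction

The smooth realization problem goes back to von Neumann [vN]:

> Is every ergodic measure-preserving transformation of finite entropy isomorphic to a $C^\infty$ diffeomorphism of a compact manifold that preserves a measure equivalent to volume?

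It is Problem 7.7 of Fayad and Katok [FK], and it motivates the work of Foreman and Weiss [FW1, FW2, FW3]. It is listed as open in [B+, §5.1] and [GK].

**Previous results.** Kushnirenko [Ku] proved that finite entropy is necessary. To my knowledge, this has been the only known restriction when the manifold is arbitrary. Further restrictions are known in dimensions one and two (see [FK, Pe]). Katok and Thouvenot [KT] found slow entropy obstructions for actions of $\mathbb Z^k$ with $k\ge2$.

In the positive direction, Lind and Thouvenot [LT] realized every ergodic transformation of finite entropy as a volume-preserving *homeomorphism* of the torus. Smooth models are known for special classes, including those of [AK], Bernoulli shifts [Ka], and strongly uniform circular systems with fast-growing parameters [FW1]. Foreman and Weiss [FW2] showed that circular systems reproduce the joining structure of odometer based systems. They deduced that smooth systems are unclassifiable [FW3]. Results of that kind have been read as weak evidence for a positive answer [GK].

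**New results.** A *smooth system* is a triple $(M,f,\mu)$, where $M$ is a compact manifold, $f:M\to M$ is $C^{1+\alpha}$ for some $\alpha\in(0,1]$, and $\mu$ is an invariant probability measure absolutely continuous with respect to volume. The map need not be invertible, $\mu$ need not be ergodic, and its density need only be integrable. We allow $M$ to have boundary. In that case $f$ extends to a $C^{1+\alpha}$ self-map of the double of $M$, so we may always assume that $M$ is closed.

An automorphism of a standard probability space is a *smooth factor* if it is a factor of the natural extension of a smooth system. Every transformation with a smooth model is a smooth factor.

Two ergodic automorphisms are *Kakutani equivalent* if they have isomorphic first-return maps to some sets of positive measure.

**Theorem A.** *There is a subshift $\mathbb K$ on a finite alphabet, of zero topological entropy, with the following property. Let $\nu$ be an ergodic invariant measure on $\mathbb K$, and let $T$ be $(\mathbb K,\nu)$ or any ergodic extension of it. Then no ergodic automorphism Kakutani equivalent to $T$ is a smooth factor. In particular, $(\mathbb K,\nu)$ has no smooth model.*

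The subshift is explicit and is an extension of the dyadic odometer.

**Corollary B.** *Among the automorphisms that are not smooth factors there are a mixing automorphism of entropy zero and K-automorphisms of every entropy in $(0,\infty)$.*

**Theorem C.** *The smooth factors form a meager subset of the group of automorphisms of $[0,1]$ with the weak topology.*

These results also answer negatively the three questions of Rodriguez Hertz in [B+, §5.1]. The first two ask for realization up to isomorphism and up to Kakutani equivalence. The third asks whether realizability up to Kakutani equivalence implies realizability. A generic automorphism has rank one, so it is Kakutani equivalent to an irrational rotation [ORW]. By Theorem C it has no smooth model.

**The obstruction.** Logarithms are to base 2. The distance between two probability measures is $\sup_E|p(E)-p'(E)|$. An *$r$-mixture* on a product of two countable sets is a convex combination of at most $r$ product probability measures.

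Let $Y=(Y_t)$ be a stationary process with finitely many values, and write $Y[a,b)=(Y_a,\dots,Y_{b-1})$. Let $R_\varepsilon(n)=\log r$, where $r$ is least such that the law of the pair
$$\big(Y[-n,0),\ Y[0,n)\big)$$
is at distance at most $\varepsilon$ from an $r$-mixture. Taking marginals shows that $R_\varepsilon(n)$ is nondecreasing in $n$. Put
$$\mathcal S(Y)=\sum_{n\ge1}\frac{R_{1/2}(n)}{n^2}.$$

In a smooth system, call a Borel set $E$ *regular* if $\mu\{x:\operatorname{dist}(x,\partial E)\le t\}=O(\sqrt t)$. Call a function *regular* if it has finitely many values and its level sets are regular.

**Theorem D.** *Let $(M,f,\mu)$ be a smooth system, $P$ a regular function, and $Y_t=P\circ f^t$. Then for every $\varepsilon\in(0,1)$,*
$$\sum_{n\ge1}\frac{R_\varepsilon(n)}{n^2}<\infty .$$

With mutual information in place of $R_\varepsilon(n)$, this sum converges for every finite-valued stationary process, by telescoping. But $R_\varepsilon$ is a version of Wyner's common information [Wy], which can be much larger than mutual information. Our subshift exploits this gap at many scales at once, in a way that survives approximate coding and time change.

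**Sources of ideas.** Shadowing by means of a right inverse of the linearized orbit equation is classical; see [CP]. Lemma 2.2 is modelled on the determinant argument of Craig and Simon [CS] for the density of states. Lemma 3.2 is the Hadamard matrix estimate used for two-source extractors by Chor and Goldreich [CG]. The patterns in Section 4 are Feldman's [Fe].

## 2. Proof of Theorem D

### 2.1 Regular functions and coordinates

**Lemma 2.1.** *Regular sets form an algebra that contains arbitrarily small balls about every point. Every finite-valued measurable function agrees, off a set of arbitrarily small measure, with a regular function taking values in the same set.*

*Proof.* The algebra property follows from $\partial(E\cup E')\subset\partial E\cup\partial E'$. Fix $x$. By Fubini's theorem, $\int|\operatorname{dist}(x,y)-s|^{-1/2}d\mu(y)<\infty$ for almost every $s\in(0,1)$. For these $s$, the ball of radius $s$ about $x$ is regular, by Markov's inequality. So the algebra generates the Borel sets, and the last assertion follows. ∎

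Fix $(M,f,\mu)$ and $P$ as in Theorem D, and let $d=\dim M$. The case $d=0$ is trivial. Partition $M$ into finitely many regular sets $M_j$, on each of which $P$ is constant, and each of which has closure inside a coordinate chart. Translate the charts so that their images are disjoint, and use the $j$th chart on $M_j$.

This identifies $M$ with a bounded Borel set $\Omega_0\subset\mathbb R^d$. The measure $\mu$ becomes $\rho\,dx$ with $\rho\in L^1(\mathbb R^d)$, and $f$ becomes a Borel map $F$. Extend $F$ and $P$ by constants to the rest of $\mathbb R^d$.

Let $\partial=\bigcup_j\partial M_j$. Let $r(x)$ be a small fixed multiple of $\min\{1,\operatorname{dist}(x,\partial),\operatorname{dist}(fx,\partial)\}$, with distances measured in $M$. Then there is a constant $L\ge1$ such that:

- **(a)** on the open Euclidean ball of radius $r(x)$ about $x\in\Omega_0$, the function $P$ is constant, $F$ is $C^1$, $\|DF\|\le L$, and $\|DF(y)-DF(y')\|\le L|y-y'|^\alpha$;
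- **(b)** $\mu\{r\le t\}\le L\sqrt t$ for all $t>0$.

These are the only properties of the system that we use, apart from the invariance of $\rho\,dx$.

### 2.2 The linearized orbit equation

For almost every $x$, define $D_n(x):(\mathbb R^d)^{n+1}\to(\mathbb R^d)^n$ by
$$(D_n(x)\xi)_t=\xi_t-DF(F^{t-1}x)\,\xi_{t-1},\qquad 1\le t\le n.$$
We use Euclidean norms. Deleting the first $d$ columns of $D_n$ leaves a triangular matrix with ones on the diagonal. By the Cauchy–Binet formula and (a),
$$\det(D_nD_n^*)\ge1,\qquad \|D_n\|\le1+L.\tag{2.1}$$
Let $D_n^+=D_n^*(D_nD_n^*)^{-1}$. This is a right inverse of $D_n$, and $\|D_n^+\|^{-1}=\min_{|u|=1}|D_n^*u|$.

Put $\ell_n=\max(0,\log\|D_n^+\|)$. Let $t_k$ be the least $t\ge0$ with $\mu\{\ell_{2^k}>t\}\le\varepsilon/2$. Then $\mu\{\ell_{2^k}\ge t_k\}\ge\varepsilon/2$.

**Lemma 2.2.** $\displaystyle\sum_{k\ge0}2^{-k}t_k\le\frac{4d}{\varepsilon}\log(1+L)$.

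*Proof.* Let $N=2^{k_0}$. Write the $dN$ singular values of $D_N(x)$ as $(1+L)2^{-\lambda_j}$. By (2.1), $\lambda_j\ge0$ and
$$\sum_j\lambda_j\le dN\log(1+L).\tag{2.2}$$

Fix $t>0$ and $k\le k_0$. Divide $(0,N]$ into intervals $(a,a+2^k]$, and suppose that $m$ of them satisfy $\ell_{2^k}(F^ax)\ge t$. On vectors supported in $(a,a+2^k]$, the operator $D_N(x)^*$ acts as $D_{2^k}(F^ax)^*$, and its values are supported in $[a,a+2^k]$. So each of the $m$ intervals supports a unit vector $u$ with $|D_N^*u|\le2^{-t}$.

These $m$ vectors are orthonormal, and each coordinate lies in the support of at most two of their images. Hence $D_N^*$ has norm at most $\sqrt2\,2^{-t}\le(1+L)2^{-t}$ on their span. By the min–max principle, at least $m$ of the $\lambda_j$ are at least $t$.

If $t\le t_k$, invariance of $\mu$ gives $\mathbb E\,m\ge(\varepsilon/2)N2^{-k}$. Using the least such $k$, we obtain
$$\mathbb E\,\#\{j:\lambda_j\ge t\}\ \ge\ \frac{\varepsilon N}4\sum_{k\le k_0}2^{-k}\mathbf 1_{\{t\le t_k\}}.$$
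Integrate over $t>0$, apply (2.2), and let $k_0\to\infty$. ∎

### 2.3 Decoupling the past from the future

The idea is that a small kick at time $n$ hardly changes the law of the name of an orbit. A random kick then makes the future forget all but a bounded amount of information about the past.

**Proposition 2.3.** *There are constants $C_0,n_0$ with the following property. If $B\ge n\ge n_0$ and $\mu\{\|D_{2n}^+\|>B\}\le\varepsilon/2$, then $R_\varepsilon(n)\le C_0\log B$.*

*Proof.* Implied constants do not depend on $n$ or $B$, and $o(1)$ refers to $n\to\infty$, uniformly in $B\ge n$. Put
$$h=B^{-3/\alpha},\qquad \sigma=hB^{-3},\qquad \eta=2\sqrt d\,B\sigma .$$

For $\xi=(\xi_0,\dots,\xi_{2n})\in(\mathbb R^d)^{2n+1}$, define
$$G(\xi)=\big(\xi_t-F(\xi_{t-1})\big)_{t=1}^{2n},\qquad \Xi(\xi)=(\xi_0,G(\xi)).$$
The map $\Xi$ is a bijection. The *name* of $\xi$ is $(P(\xi_0),\dots,P(\xi_{2n-1}))$.

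For $v\in[0,\sigma]^d$, let $\bar v\in(\mathbb R^d)^{2n}$ have entry $v$ in place $n$ and zeros elsewhere. Put $\Gamma_v(x)=\Xi^{-1}(x,\bar v)$. This is the orbit of $x$, kicked by $v$ at time $n$. Let $p_v$ be the law of its name when $x$ has law $\mu$. Thus $p_0$ is the law of $Y[0,2n)$.

*Step 1: good points.* Take a grid of open cubes of side $h$ in $(\mathbb R^d)^{2n+1}$. For a cube $C$, let $C'$ be the set of its points at distance more than $\eta$ from $\partial C$. Call $x\in\Omega_0$ *good* if

1. $\|D_{2n}(x)^+\|\le B$;
2. $r(F^tx)>\sqrt d\,h$ for $0\le t\le2n$;
3. $\Gamma_0(x)\in C'$ for some cube $C$.

By (b), condition 2 fails with probability $O(n\sqrt h)=o(1)$. By averaging over translates, we can place the grid so that condition 3 fails with probability $O(n\eta/h)=o(1)$. So the set $E$ of good points has $\mu(E)\ge1-\varepsilon/2-o(1)$.

*Step 2: a change of variables in one cube.* Fix $v$. For each cube $C$ that meets $\Gamma_0(E)$, choose a good point $x_C$ with $\Gamma_0(x_C)\in C$, and put $D=D_{2n}(x_C)$. By (a), the name is constant on $C$ and $G$ is $C^1$ on $C$. The matrix $DG-D$ has only one nonzero block diagonal, so on $C$
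$$\|DG-D\|\le L(\sqrt d\,h)^\alpha=O(B^{-3}).$$
Define
$$\Psi(\xi)=\xi+D^+\big(G(\xi)-D\xi\big),\qquad \xi\in C.$$
Then $D\circ\Psi=G$, and the derivative $\Psi'$ satisfies $\|\Psi'-I\|=O(B^{-2})\le\frac12$. Since $C$ is convex, $\Psi$ is a $C^1$ diffeomorphism onto its image.

We have $|D^+\bar v|\le\eta/2$. By the contraction principle, the map
$$\Theta(\xi)=\Psi^{-1}\big(\Psi(\xi)+D^+\bar v\big)$$
is defined on $C'$. It is a $C^1$ injection into $C$ that moves points by at most $\eta$. It satisfies $G\circ\Theta=G+\bar v$ and
$$|\det\Theta'|=\big(1+O(B^{-2})\big)^{2d(2n+1)}=1+o(1).$$

On $C$, the map $\Xi$ is a $C^1$ diffeomorphism with Jacobian one. In the coordinates given by $\Xi$, the map $\Theta$ has the form
$$(x,\gamma)\mapsto(\phi(x,\gamma),\ \gamma+\bar v).$$
So its Jacobian equals $\det\partial_x\phi$. Put $\Phi(x)=\phi(x,0)$. On the open set $\Gamma_0^{-1}(C')$, the map $\Phi$ is a $C^1$ injection, and
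$$|\det\Phi'|=1+o(1),\qquad|\Phi(x)-x|\le\eta,\qquad\Gamma_v(\Phi(x))=\Theta(\Gamma_0(x))\in C.$$

*Step 3: the kick hardly changes the law.* The last relation shows that the maps $\Phi$ from different cubes have disjoint images. Together they give an injection $\Phi$ on $E$ such that $\Gamma_v(\Phi x)$ and $\Gamma_0(x)$ have the same name.

Let $\tilde\rho$ be continuous with compact support. Since $\Phi$ is injective and $|\det\Phi'|\ge\frac12$,
$$\int_E|\rho\circ\Phi-\rho|\,dx\le3\|\rho-\tilde\rho\|_1+\operatorname{Leb}(\Omega_0)\sup_{|y-y'|\le\eta}|\tilde\rho(y)-\tilde\rho(y')|.$$
As $\tilde\rho$ is arbitrary, the left side is $o(1)$, uniformly in $v$. By change of variables, $\mu(\Phi(E_1))\ge\mu(E_1)-o(1)$ uniformly over Borel sets $E_1\subset E$.

Apply this to the set of good points whose name lies in a given set $\mathcal W$. We get $p_v(\mathcal W)\ge p_0(\mathcal W)-\varepsilon/2-o(1)$. Thus every $p_v$ is within $\varepsilon/2+o(1)$ of $p_0$.

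*Step 4: a random kick.* Let $v$ be uniform on $[0,\sigma]^d$ and independent of $x$. The law of the name of $\Gamma_v(x)$ is still within $\varepsilon/2+o(1)$ of $p_0$. The first half of this name is a function of $x$. The second half is a function of $F^nx+v$.

Let $Z$ be a nearest point to $F^nx$ in the lattice $(\sigma/B)\mathbb Z^d$. In the second half, replace $F^nx+v$ by $Z+v$. Conditionally on $x$, this changes the law by at most $d/B$. After the replacement, the two halves are conditionally independent given $Z$.

Since $\Omega_0$ is bounded, $Z$ takes $O((B/\sigma)^d)\le B^{C_0}$ values. So for large $n$, the law $p_0$ is within $\varepsilon$ of a $B^{C_0}$-mixture. ∎

*Proof of Theorem D.* Apply Proposition 2.3 with $n=2^{k-1}$ and $B=\max(n,2^{t_k})$. This gives $R_\varepsilon(2^{k-1})\le C_0(k+t_k)$ for large $k$. By Lemma 2.2, $\sum_k2^{-k}R_\varepsilon(2^k)<\infty$. The theorem follows because $R_\varepsilon$ is nondecreasing. ∎

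## 3. Two lemmas on mixtures

The first lemma passes approximation by mixtures from one pair of random variables to another.

**Lemma 3.1.** *Let $Y^-,Y^+,U,V$ be discrete random variables of finite entropy, and put*
$$\Delta=H(U\mid Y^-)+H(V\mid Y^+)-H(U,V\mid Y^-,Y^+)\ \ge0.$$
*Suppose that the law of $(Y^-,Y^+)$ is within $\frac12$ of an $r$-mixture. Then there is an $r$-mixture $\Pi$ such that, for every set $\mathcal G$ and every $t>0$,*
$$\mathbb P\big((U,V)\in\mathcal G\big)\le\frac12+\frac{\Delta+1}t+2^t\,\Pi(\mathcal G).$$

*Proof.* Let $\Pi_0$ be the given mixture. Write $a,a',u,v$ for values of $Y^-,Y^+,U,V$, and set
$$\Pi(u,v)=\sum_{a,a'}\Pi_0(a,a')\,p(u\mid a)\,p(v\mid a').$$
Conditional laws given null events are chosen arbitrarily. This $\Pi$ is an $r$-mixture.

The random variable
$$Z=\log\frac{p(U,V\mid Y^-,Y^+)}{p(U\mid Y^-)\,p(V\mid Y^+)}$$
has $\mathbb EZ=\Delta$ and $\mathbb E\max(-Z,0)\le\mathbb E2^{-Z}\le1$. Hence $\mathbb P(Z>t)\le(\Delta+1)/t$.

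Let $\psi(a,a')=\mathbb P((U,V)\in\mathcal G,\ Z\le t\mid a,a')$, with $\psi=0$ at null pairs. Since $0\le\psi\le1$,
$$\mathbb E\,\psi(Y^-,Y^+)\le\tfrac12+\int\psi\,d\Pi_0\le\tfrac12+2^t\Pi(\mathcal G).$$
Add the two estimates. ∎

The second lemma gives a test that well-spread product measures rarely pass. For each $m$, fix a linear identification of $\{0,1\}^m$ with the field $\mathbb F_{2^m}$. For $b\le m$, let $\operatorname{pr}_b$ be the projection onto the first $b$ coordinates.

**Lemma 3.2.** *Let $\beta$ and $\beta'$ be measures of mass at most one on $\mathbb F_{2^m}$ and on $\mathbb F_{2^m}\times\{0,1\}^b$ respectively. Suppose that $\beta(u)\le2^{-3m/4}$ and $\sum_\omega\beta'(v,\omega)\le2^{-3m/4}$ for all $u,v$. Then*
$$(\beta\times\beta')\{(u,v,\omega):\omega=\operatorname{pr}_b(uv)\}\le2^{-b}+2^{-m/4}.$$

*Proof.* For $\lambda\in\{0,1\}^b$, put $\beta'_\lambda(v)=\sum_\omega(-1)^{\lambda\cdot\omega}\beta'(v,\omega)$. The left side equals
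$$2^{-b}\sum_\lambda\sum_{u,v}\beta(u)\,\beta'_\lambda(v)\,(-1)^{\lambda\cdot\operatorname{pr}_b(uv)}.$$
The term $\lambda=0$ contributes at most $2^{-b}$. For $\lambda\ne0$, the matrix $\big((-1)^{\lambda\cdot\operatorname{pr}_b(uv)}\big)_{u,v}$ has orthogonal rows, so its norm is $2^{m/2}$. Both $\beta$ and $\beta'_\lambda$ have $\ell^2$ norm at most $2^{-3m/8}$. So the inner sum has absolute value at most $2^{-m/4}$. ∎

## 4. The subshift

### 4.1 Construction

For $i\ge0$, let
$$N_i=2^{i+4},\qquad\mathcal A_i=\{1,\dots,N_i\}\times\{0,1\}\times\{0,1\}.$$
The three coordinates of a letter are its *pattern symbol*, its *data bit* and its *check bit*.

We define substitutions $\zeta_i:\mathcal A_{i+1}\to\mathcal A_i^{\Lambda_i}$ inductively, and put $q_0=1$ and $q_{i+1}=q_i\Lambda_i$. Given $q_i$, choose a power of two $J=J_i\ge4$ so large that
$$J\ge q_i,\qquad\Lambda_i:=4^J\,2^{4^J}\ \ge\ 12\,N_{i+1}\,N_i^{|\mathcal A_{i+1}|}.\tag{4.1}$$

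**Data.** Concatenate all binary words of length $4^J$, each once, in lexicographic order. Extend the result to a $\Lambda_i$-periodic sequence indexed by $\mathbb Z$.

**Checks.** Let $J\le k<2J$, and put $m=2^k$ and $b=m/J$. Note that $J$ divides $m$, and $m$ divides $4^J$. Let $a_{k,s}\in\mathbb F_{2^m}$ be the data word on the interval $[sm,(s+1)m)$. In the $b$ positions of this interval that are congruent to $k$ modulo $J$, write the check bits
$$\operatorname{pr}_b(a_{k,s-2}\;a_{k,s}).\tag{4.2}$$
As $k$ and $s$ vary, this defines exactly one check bit at each position. The check sequence is also $\Lambda_i$-periodic. By the choice of the data,
$$\text{as $s$ runs over one period, $a_{k,s}$ takes each value in $\mathbb F_{2^m}$ equally often.}\tag{4.3}$$

**Patterns.** Number the letters of $\mathcal A_{i+1}$ as $j=1,\dots,|\mathcal A_{i+1}|$. The pattern symbols of $\zeta_i(j)$ are the first $\Lambda_i$ terms of the periodic sequence with period
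$$\underbrace{1\cdots1}_{N_i^j}\ \underbrace{2\cdots2}_{N_i^j}\ \cdots\ \underbrace{N_i\cdots N_i}_{N_i^j}.$$
The data and check bits of $\zeta_i(j)$ are those defined above on $[0,\Lambda_i)$. They do not depend on $j$.

Extend substitutions to words by concatenation. Put $w_i=\zeta_0\circ\dots\circ\zeta_{i-1}:\mathcal A_i\to\mathcal A_0^{q_i}$, with $w_0$ the identity. Let $\mathbb K_i$ be the set of all shifts of the sequences $w_i(y)$, $y\in\mathcal A_i^{\mathbb Z}$. These are nested nonempty subshifts. Define
$$\mathbb K=\bigcap_i\mathbb K_i.$$
It has at most $q_i|\mathcal A_i|^2$ words of length $q_i$, so its topological entropy is zero.

Each point of $\mathbb K$ has a unique decomposition into *$i$-blocks* $w_i(a)$, $a\in\mathcal A_i$. This follows by induction from two facts. The substitution $\zeta_i$ is injective. And the data sequence has least period $\Lambda_i$: a smaller least period would divide $\Lambda_i/2$, and some word in the list would then be repeated.

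Thus each $i$-block has a letter in $\mathcal A_i$ and an *index* in $\mathbb Z/\Lambda_i$, namely its position inside its $(i+1)$-block. Its data and check bits depend only on its index. The positions of the blocks give a factor map onto the dyadic odometer. In particular, invariant measures on $\mathbb K$ have no atoms.

### 4.2 Blocks can be read in the presence of errors

Let $\operatorname{lcs}(u,u')$ be the length of a longest common subsequence of two words. Put
$$\operatorname{ed}(u,u')=|u|+|u'|-2\operatorname{lcs}(u,u').$$
This is the least number of insertions and deletions that turn $u$ into $u'$. It is a metric, and it is subadditive under concatenation. A *subword* always consists of consecutive symbols.

**Lemma 4.1.** *For all $i$ and all words $y,y'$ over $\mathcal A_i$,*
$$\frac{\operatorname{ed}(w_i(y),w_i(y'))}{q_i}\ \ge\ \frac12\operatorname{ed}(y,y')-\frac{|y|+|y'|}{N_i}.$$

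*Proof.* Let $\kappa_i=1-3\sum_{j<i}1/N_j$, so $\frac12\le\kappa_i\le1$. Consider two statements.

- $(\mathrm I_i)$: if $a\ne a'$ are in $\mathcal A_i$, and $u,u'$ are subwords of $w_i(a),w_i(a')$, then $\operatorname{ed}(u,u')\ge\kappa_i(|u|+|u'|)-q_i/N_i$.
- $(\mathrm{II}_i)$: the inequality of the lemma holds with $\kappa_i$ in place of $\frac12$.

Statement $(\mathrm I_0)$ is clear. Write $q=q_i$ and $N=N_i$.

*$(\mathrm I_i)$ implies $(\mathrm{II}_i)$.* Fix a maximum order-preserving matching of equal symbols between $w_i(y)$ and $w_i(y')$. Join a block of the first word to a block of the second if they contain a matched pair. The edges of this bipartite graph do not cross, so there are at most $|y|+|y'|$ of them. Call an edge *equal* if its two blocks have the same letter.

Vertex-disjoint equal edges give a common subsequence of $y$ and $y'$. By König's theorem, the equal edges can be covered by at most $\operatorname{lcs}(y,y')$ blocks. So they carry at most $q\operatorname{lcs}(y,y')$ matched pairs.

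For each other edge, take the shortest pair of subwords containing its matched pairs. These subwords are pairwise disjoint and contain no other matched symbols. Let $n_1$ be their total length, and let $n_2$ be the number of unmatched symbols outside them. Counting all symbols gives
$$n_1+n_2\ge q(|y|+|y'|)-2q\operatorname{lcs}(y,y')=q\operatorname{ed}(y,y').$$
By $(\mathrm I_i)$, the total number of unmatched symbols is at least $\kappa_in_1-(|y|+|y'|)q/N+n_2$. This proves $(\mathrm{II}_i)$.

*$(\mathrm{II}_i)$ implies $(\mathrm I_{i+1})$.* Let $u,u'$ be subwords of $w_{i+1}(j),w_{i+1}(j')$ with $j<j'$. Delete at most $2q$ symbols from each to obtain $w_i(y)$ and $w_i(y')$, where $y,y'$ are subwords of $\zeta_i(j),\zeta_i(j')$. Put $t=N^j$.

The pattern symbols of $y'$ form at most $|y'|/(Nt)+2$ constant runs. In a common subsequence, these runs are matched into disjoint intervals of $y$. An interval of $y$ of length $l$ contains at most $l/N+t$ copies of any given pattern symbol. Hence
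$$\operatorname{lcs}(y,y')\le\frac{|y|+|y'|}N+2t.$$
By $(\mathrm{II}_i)$,
$$\operatorname{ed}(u,u')\ge\kappa_{i+1}\,q(|y|+|y'|)-4qt-4q\ge\kappa_{i+1}(|u|+|u'|)-12qt.$$
Finally, $12qt\le q_{i+1}/N_{i+1}$ by (4.1). ∎

## 5. Processes that approximately read $\mathbb K$

Let $f$ be an automorphism of a probability space $(\Omega,\mu)$, not necessarily ergodic. A *spelling of mean $c$*, where $0<c<\infty$, is a measurable map $g$ from $\Omega$ to finite, possibly empty, words over $\mathcal A_0$ such that:

- the length $|g|$ is integrable, and its ergodic averages converge almost everywhere to the constant $c$;
- for almost every $x$, the concatenation $\cdots g(f^{-1}x)\,g(x)\,g(fx)\cdots$ belongs to $\mathbb K$.

Write $W[a,b)$ for the random word $g(f^ax)\cdots g(f^{b-1}x)$. Fix $\delta=10^{-5}$.

**Proposition 5.1.** *Let $g$ be a spelling of mean $c$. Let $Y_t=P\circ f^t$, where $P$ is a finite-valued measurable function on $\Omega$. Suppose there is a constant $C$ such that, for every large $n$, some random word $\widehat W_n$ satisfies*
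$$\mathbb E\operatorname{ed}\big(\widehat W_n,W[0,n)\big)\le\delta cn,\qquad H\big(\widehat W_n\mid Y[0,n)\big)\le C.$$
*Then $\mathcal S(Y)=\infty$.*

*Proof.* We show that every sufficiently late stage $i$ of the construction contributes at least $c/128$ to the sum. Write $q,J,\Lambda$ for $q_i,J_i,\Lambda_i$. Below, $o(1)$ refers to $i\to\infty$, uniformly in $k\in[J,2J)$.

Put $n_k=\lceil3q/c\rceil\,2^k$. For large $i$,
$$3q\,2^k\le cn_k\le4q\,2^k.\tag{5.1}$$

Let $X[a,b)$ be the word over $\{0,1\}^2$ that lists the data and check bits of the $i$-blocks whose first symbol lies in $W[a,b)$. This family is stationary, and $X[a,b)X[b,b')=X[a,b')$. Its members have integrable length, and hence finite entropy.

For each $\tau\in\mathbb Z/\Lambda$,
$$\mathbb E\,\#\{i\text{-blocks of index }\tau\text{ starting in }W[0,n)\}=\frac{cn}{q\Lambda}.\tag{5.2}$$
Indeed, the expectation is proportional to $n$ by stationarity, and the count differs from $|W[0,n)|/(q\Lambda)$ by at most one. In particular, $\mathbb E|X[0,n)|=cn/q$.

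Put $e(n)=H(X[0,n)\mid Y[0,n))$.

**Step 1: for large $i$, $e(n_J)\le2^J/100$.**

In this step let $m=2^J$, $n=n_J$ and $X=X[0,n)$. Let $y$ be the word over $\mathcal A_i$ that lists the letters of the $i$-blocks starting in $W[0,n)$. Then $\mathbb E|y|\le4m$ and $\operatorname{ed}(w_i(y),W[0,n))\le2q$.

Choose, as a function of $\widehat W_n$, a word $\hat y$ that minimizes $\operatorname{ed}(w_i(\hat y),\widehat W_n)$. Put $D=\operatorname{ed}(w_i(y),w_i(\hat y))/q$. The triangle inequality gives
$$D\le\frac2q\operatorname{ed}(\widehat W_n,W[0,n))+4,$$
so $\mathbb ED\le8\delta m+4$. Also $|\hat y|\le|y|+D$. By Lemma 4.1,
$$\operatorname{ed}(y,\hat y)\le3D+4|y|/N_i.$$
Let $\widehat X$ be $\hat y$ with its pattern symbols erased. Since $N_i\to\infty$, we have $\mathbb E\operatorname{ed}(X,\widehat X)\le25\delta m$ for large $i$.

Given $\widehat X$, we can specify $X$ by an optimal left-to-right editing script. The instructions are "keep", "delete", four kinds of "insert", and a final "stop". Give "keep" weight $1-6\delta$, give each other instruction weight $\delta$, and multiply weights along a script. The weights of all scripts sum to at most one. By Gibbs' inequality,
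$$H(X\mid\widehat X)\le4m\log\frac1{1-6\delta}+(25\delta m+1)\log\frac1\delta\le\frac m{200}+17.$$
Since $e(n)\le C+H(X\mid\widehat X)$, the claim follows.

**Step 2: choice of scales.**

For $J\le k<2J$, let $\Delta_k$ be the quantity $\Delta$ of Lemma 3.1 for
$$Y^-=Y[-n_k,0),\quad Y^+=Y[0,n_k),\quad U=X[-n_k,0),\quad V=X[0,n_k).$$
The pair $(U,V)$ determines $X[-n_k,n_k)$. So $0\le\Delta_k\le2e(n_k)-e(n_{k+1})$. Telescoping and Step 1 give
$$\sum_{k=J}^{2J-1}2^{-k}\Delta_k\le2\cdot2^{-J}e(n_J)\le\frac1{50}.$$
Hence at least $J/2$ of these $k$ satisfy
$$\Delta_k\le\frac{2^k}{25J}.\tag{5.3}$$

**Step 3: for large $i$, (5.3) implies $R_{1/2}(n_k)>2^k/8$.**

Now let $m=2^k$ and $b=m/J$. Then $m/\log m\le b\le m/4$ and $\Delta_k\le b/25$. Suppose that $R_{1/2}(n_k)\le m/8$. Lemma 3.1 gives a mixture
$$\Pi=\sum_{j=1}^rc_j\,\beta_j\times\beta'_j,\qquad r\le2^{m/8},$$
on pairs of words over $\{0,1\}^2$. Taking $t=b/2$, we have for every set $\mathcal G$
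$$\mathbb P\big((U,V)\in\mathcal G\big)\le\frac12+\frac2{25}+o(1)+2^{b/2}\,\Pi(\mathcal G).\tag{5.4}$$
We construct a set $\mathcal G$ that violates this.

Consider pairs of words that both have length at least $2m$. Number the positions so that the left word ends at $-1$ and the right word starts at $0$. For each offset $l\in[0,m)$, define:

- $u_l\in\mathbb F_{2^m}$, the data word on $[-l-m,-l)$;
- $v_l\in\mathbb F_{2^m}$, the data word on $[m-l,2m-l)$;
- $\omega_l\in\{0,1\}^b$, the check bits at the positions of $[m-l,2m-l)$ congruent to $k-l$ modulo $J$.

Here $u_l$ depends only on the left word, and $(v_l,\omega_l)$ depends only on the right word.

Call $a\in\mathbb F_{2^m}$ *heavy* if $\beta_j\{u_l=a\}>2^{-3m/4}$ or $\beta'_j\{v_l=a\}>2^{-3m/4}$ for some $j$ and $l$. There are at most $2rm\,2^{3m/4}$ heavy elements.

Let $\mathcal G$ be the set of pairs as above such that, for some $l$, neither $u_l$ nor $v_l$ is heavy and $\omega_l=\operatorname{pr}_b(u_lv_l)$. For each $j$ and $l$, apply Lemma 3.2 to the laws of $u_l$ under $\beta_j$ and of $(v_l,\omega_l)$ under $\beta'_j$, with heavy values removed. This gives
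$$\Pi(\mathcal G)\le m(2^{-b}+2^{-m/4})\le2m\,2^{-b}.$$
So the last term of (5.4) is $o(1)$.

Now consider the actual pair $(U,V)$. By (5.1) and the ergodic theorem, with probability $1-o(1)$ both $W[-n_k,0)$ and $W[0,n_k)$ have length at least $2qm$. Then $|U|,|V|\ge2m$.

On this event, write the index of the first block listed in $V$ as $\tau=(s-1)m+l$ with $0\le l<m$. For this $l$ we have $u_l=a_{k,s-2}$ and $v_l=a_{k,s}$. By (4.2), $\omega_l=\operatorname{pr}_b(u_lv_l)$.

By (5.1) and (5.2), each value of $\tau$ has probability at most $4m/\Lambda$. By (4.3), each value of $a_{k,s-2}$ then has probability at most $4m2^{-m}$, and the same holds for $a_{k,s}$. So the probability that one of the two is heavy is at most
$$2\cdot2rm\,2^{3m/4}\cdot4m\,2^{-m}\le16m^2\,2^{-m/8}=o(1).$$
Thus $\mathbb P((U,V)\in\mathcal G)=1-o(1)$, which contradicts (5.4) for large $i$.

**Step 4: summation.**

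For each $k$ satisfying (5.3), monotonicity, Step 3 and (5.1) give
$$\sum_{n_k\le n<2n_k}\frac{R_{1/2}(n)}{n^2}\ge\frac{R_{1/2}(n_k)}{2n_k}\ge\frac c{64q}.$$
There are at least $J/2$ such $k$, and $J\ge q$ by (4.1). Hence
$$\sum_{n\ge n_J}\frac{R_{1/2}(n)}{n^2}\ge\frac c{128}.$$
This holds for all large $i$, and $n_J\to\infty$ as $i\to\infty$. So the tails of the series do not tend to zero, and $\mathcal S(Y)=\infty$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Let $T$ be ergodic, with a factor map $z(\cdot)$ onto $(\mathbb K,\nu)$. Let $S$ be ergodic, and suppose that the first-return maps $S_A$ and $T_{A'}$ are isomorphic.

We first define a spelling for $S$. For $x\in A$, let $x'\in A'$ be the corresponding point, and let $\tau$ be its return time to $A'$. Put
$$g(x)=z(x')_0\cdots z(x')_{\tau-1}.$$
Off $A$, let $g$ be the empty word. By Kac's lemma, $c=\mathbb E|g|$ is finite and positive. The concatenation of $g$ along almost every $S$-orbit is a shift of some $z(x')$. Since $S$ is ergodic, $g$ is a spelling of mean $c$.

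Suppose that $S$ is a factor of the natural extension $(\Omega,\hat\mu,\hat f)$ of a smooth system $(M,f,\mu)$. Pull $g$ back to $\Omega$. It remains a spelling of mean $c$.

Let $\pi:\Omega\to M$ be the projection. The $\sigma$-algebras generated by the maps $\pi\circ\hat f^{-j}$ increase with $j$ and generate the whole $\sigma$-algebra. Replace $g$ by the empty word where $|g|$ is very large, and then approximate using Lemma 2.1. This gives an integer $j$ and a regular word-valued function $P$ on $M$ such that
$$\mathbb E\operatorname{ed}\big(g,\ P\circ\pi\circ\hat f^{-j}\big)\le\delta c.$$

Put $Y_t=P\circ\pi\circ\hat f^{\,t-j}$, and let $\widehat W_n$ be the concatenation $Y_0\cdots Y_{n-1}$. By subadditivity of $\operatorname{ed}$, Proposition 5.1 applies with $C=0$. So $\mathcal S(Y)=\infty$. But $Y$ has the law of the process $P\circ f^t$, so $\mathcal S(Y)<\infty$ by Theorem D. This is a contradiction. ∎

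*Proof of Corollary B.* We use four published theorems.

1. Every nonatomic ergodic automorphism has a mixing first-return map [FO].
2. Every ergodic automorphism of positive entropy is Kakutani equivalent to a K-automorphism [OS].
3. For every $h>0$, every ergodic automorphism is isomorphic to the product of a Bernoulli shift and an automorphism of entropy less than $h$ [Au].
4. A Bernoulli shift of finite entropy is a factor of every ergodic automorphism of larger entropy [Si].

By Abramov's formula, Kakutani equivalence preserves both zero entropy and finite entropy. Applying (1) to $(\mathbb K,\nu)$ and using Theorem A gives the mixing example.

Apply (2) to the product of $(\mathbb K,\nu)$ with the Bernoulli $(\frac12,\frac12)$ shift. This gives a K-automorphism $T_1$ of finite entropy, and by Theorem A it is not a smooth factor. Given $h\in(0,\infty)$, use (3) to write $T_1\cong T_2\times B$ with $B$ Bernoulli and $h(T_2)<h$.

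By (4), $B$ is a factor of a toral automorphism. A product of two smooth factors is a smooth factor, so $T_2$ is not one. The product of $T_2$ with a Bernoulli shift of entropy $h-h(T_2)$ is a K-automorphism of entropy $h$. It has $T_2$ as a factor, so it is not a smooth factor. ∎

## 7. Proof of Theorem C

Let $\lambda$ be Lebesgue measure on $[0,1]$, and let $Q$ be the indicator function of $[\frac12,1]$. Identify $\mathcal A_0$ with $\{0,\dots,63\}$. For $\theta>0$, put
$$\mathcal O_\theta=\{T:\lambda(Q\ne Q\circ T^j)>\theta\text{ for }1\le j\le63\}.$$
These sets are open. Their union contains all weakly mixing automorphisms, so it is dense.

For $s\in\mathbb N$, let $\mathcal F_{\theta,s}$ be the set of $T$ for which the process $(Q\circ T^t)$ has a stationary joining with a binary process $Y$ such that
$$\mathbb P(Y_0\ne Q)\le\delta\theta/8,\qquad\mathcal S(Y)\le s.$$
By Lemma 2.1 and Theorem D, approximating as in Section 6, every smooth factor lies in $\bigcup_s\mathcal F_{\theta,s}$ for every $\theta$.

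Each $\mathcal F_{\theta,s}$ is closed. Indeed, the law of $(Q\circ T^t)$ depends continuously on $T$, and the stationary measures on $(\{0,1\}^2)^{\mathbb Z}$ form a compact set. Moreover, the $r$-mixtures on a finite product form a compact set. So each $R_{1/2}(n)$, and hence $\mathcal S$, is lower semicontinuous in the law of $Y$.

It is enough to use rational $\theta$. So it remains to show that every nonempty open set $\mathcal V\subset\mathcal O_\theta$ contains a point outside $\mathcal F_{\theta,s}$.

By Halmos' weak approximation theorem [Ha], $\mathcal V$ contains a cyclic permutation $T_0$ of the dyadic intervals of some length $1/N$, with $N$ as large as we like. Number these intervals as $I_a$, $a\in\mathbb Z/N$, so that $T_0I_a=I_{a+1}$. Since dyadic sets define the weak topology, we may also arrange that $\mathcal V$ contains every $T$ for which all the numbers $\lambda(TI_a\,\triangle\,I_{a+1})$ are small enough.

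Let $\ell$ be a large multiple of $N$, and let $\nu$ be an ergodic measure on $\mathbb K$. Let $T$ be the tower of constant height $\ell$ over $(\mathbb K,\nu)$, acting on $\mathbb K\times\{0,\dots,\ell-1\}$. The function
$$\psi(z,j)=z_0+j\bmod N$$
is uniformly distributed, and $\psi\circ T=\psi+1$ off the top level. The space has no atoms, so we can identify it with $[0,1]$ in such a way that $\{\psi=a\}=I_a$. For large $\ell$, we then have $T\in\mathcal V$.

The $Q$-name of the column over $z$ is a binary word $v(z_0)$ of length $\ell$. For $a\ne a'$, the words $v(a)$ and $v(a')$ differ in a proportion
$$\lambda\big(Q\ne Q\circ T_0^{|a-a'|}\big)>\theta$$
of their places. Let $g(z,0)=z_0$, and let $g$ be empty on the other levels. This is a spelling of mean $c=1/\ell$.

Suppose that $T\in\mathcal F_{\theta,s}$, with witness $Y$. Extend the joining to a joining of $T$ with $Y$, by taking the relatively independent product over the $Q$-process. For each column traversed completely during the times $[0,n)$, choose a letter $a$ for which $v(a)$ is nearest in Hamming distance to the corresponding segment of $Y$. Let $\widehat W_n$ list these letters.

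The word $\widehat W_n$ is determined by $Y[0,n)$ and the level at time zero. So $H(\widehat W_n\mid Y[0,n))\le\log\ell$. A wrong letter requires at least $\theta\ell/2$ disagreements between $Y$ and the $Q$-process in that column. Allowing for one incomplete last column, for large $n$ we get
$$\mathbb E\operatorname{ed}\big(\widehat W_n,W[0,n)\big)\le2\cdot\frac{n\delta\theta/8}{\theta\ell/2}+1=\frac{\delta cn}2+1\le\delta cn.$$
Proposition 5.1 gives $\mathcal S(Y)=\infty$, contradicting $\mathcal S(Y)\le s$. So $T\notin\mathcal F_{\theta,s}$, and the theorem follows. ∎

**Scope.** Proposition 2.3 uses the Hölder continuity of the derivative, so the results do not cover maps that are merely $C^1$. They also do not decide whether odometers themselves have smooth models.
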